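\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notion}[theorem]{}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Cs}{{\rm C}^*}
\newcommand{\K}{\mathrm{K}}
\newcommand{\KQ}{\mathbf{K}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Nfg}{\mathrm{N}_{\mathrm{fg}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tor}{tor}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[A simple limit of AH algebras which is not AH]
{Non-pure extensions, Villadsen algebras and a simple limit of AH algebras which is not AH}
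\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we construct a unital simple separable $\Cs$-algebra which is an inductive limit of unital simple AH algebras but is not an AH algebra. Thus approximate homogeneity is not a local property, even for simple $\Cs$-algebras. Dadarlat and Eilers had found a non-simple example, and Lin had shown that no simple example exists without dimension growth. The obstruction lies in a subgroup of K-theory with coefficients. It is produced by non-pure extensions and detected by the finite dimensional representations of finitely generated subalgebras. As a by-product, we obtain a simple separable nuclear $\Cs$-algebra which is not stably isomorphic to its opposite.
\end{abstract}

\maketitle

\section*{Introduction}

The first $\Cs$-algebras to be classified were defined by inductive systems, and it has always been important to recognize them without having a system at hand. In 1972, Bratteli \cite{Br} proved that a separable $\Cs$-algebra is AF as soon as its finite subsets can be approximated from finite dimensional subalgebras. Elliott \cite{Ell} obtained the corresponding result for A$\mathbb{T}$ algebras. In particular, both classes are closed under inductive limits.

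By a \emph{homogeneous block} we mean a finite direct sum of algebras $PM_k(C(X))P$, where $X$ is compact metrizable and $P$ is a projection. An \emph{AH algebra} is the limit of a sequence of homogeneous blocks. A separable $\Cs$-algebra is \emph{locally AH} if each finite subset can be approximated arbitrarily well from a subalgebra which is a homogeneous block. Every inductive limit of a sequence of AH algebras is locally AH.

For non-simple $\Cs$-algebras, Dadarlat and Eilers \cite{DE} showed in 1999 that an inductive limit of AH algebras need not be AH. Their obstruction depends on the position of the ideals in K-theory with coefficients. So it leaves open the following problem.

\begin{question}\label{question}
Is every unital simple separable locally AH algebra an AH algebra? Is the class of unital simple AH algebras at least closed under inductive limits?
\end{question}

For simple $\Cs$-algebras, the known results are positive, and they come from classification. Winter \cite{W2} dealt with $\mathcal{Z}$-stable algebras of real rank zero. In the memoir \cite{Lin}, Lin proved that a unital simple separable $\Cs$-algebra which is locally AH with no dimension growth is AH. Likewise, a unital simple separable $\mathcal{Z}$-stable algebra which is locally subhomogeneous is approximately subhomogeneous (ASH); see the introduction of \cite{ENST}. Beyond the classifiable range, local homogeneous models remain in use \cite{KT}, while recent obstructions to inductive limit decompositions, such as those in \cite{AEGL,LZ}, again rely on ideals.

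In this paper, we answer both parts of Question \ref{question} in the negative. A non-pure inclusion of K-groups kills classes with finite coefficients, and An and Liu \cite{AL} used this to hide a Bockstein obstruction from total K-theory while keeping it inside a canonical ideal. Classes are killed in the same way in an algebra $D_m$ for which the rank map gives a non-pure extension
$$
0\to \K_0(D_m)\to \Z\to \Z_m\to 0 .
$$
The classes killed by this extension are invisible to all finite dimensional representations of $D_m$. We assemble them into a Bockstein sequence which splits over each finite subgroup but does not split. A simple algebra has no ideal in which to keep this sequence. We keep it in the finitely generated subalgebras instead, by forcing each of them to have many finite dimensional representations.

Here is the main result.

\begin{theorem}\label{thmA}
There is a unital simple separable ASH algebra $A$ with a unique tracial state such that

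{\rm (i)} $A$ is the closure of an increasing union of unital simple AH subalgebras;

{\rm (ii)} no homomorphism from an AH algebra to $A$ induces an isomorphism on $\K_1$.

\noindent In particular, $A$ is locally AH, but it is not isomorphic, stably isomorphic or homotopy equivalent to an AH algebra.
\end{theorem}

So the dimension hypothesis cannot be dropped from Lin's theorem. Several ingredients of the construction are borrowed. Point evaluations are used as by Goodearl \cite{Go} and Dadarlat \cite{Da}. Twisting them by line bundles over projective spaces, and arguing with Euler classes, is due to Villadsen \cite{V}. Two inductive systems were joined through point evaluations by Hirshberg and Phillips \cite{HP}. Local splittings of a Bockstein sequence which cannot be made coherent already underlie \cite{DE}. What we add is an invariant which retains such an obstruction in a simple algebra, together with building blocks which realize it.

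The Euler class argument has a second consequence.

\begin{theorem}\label{thmB}
There is a unital simple separable ASH algebra with a unique tracial state which is not stably isomorphic to its opposite algebra.
\end{theorem}

Algebras not isomorphic to their opposites have been found among continuous trace algebras \cite{Ph}, among simple separable exact algebras \cite{PV} and, under Jensen's diamond principle, among simple nonseparable nuclear algebras \cite{FH}. These papers leave the simple separable nuclear case open. As in \cite{Ph}, our asymmetry comes from a Dixmier--Douady class. We record Theorem \ref{thmB} as a by-product, and we cannot exclude that it has been noticed elsewhere.

Our method does not decide the following.

\begin{question}
Can the algebra in Theorem \ref{thmA} have stable rank one? Is every simple separable locally AH algebra an ASH algebra?
\end{question}

Section 1 collects notation and quoted results. In Section 2, we construct $A$ and show that it is a limit of simple AH algebras. In Section 3, we extend finite dimensional representations over finite subsets of $A$. Theorems \ref{thmA} and \ref{thmB} are proved in Sections 4 and 5.

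\section{Preliminaries}

\begin{notion}\label{conv}
We write $\Z_m=\Z/m\Z$, and $\tor(G)$ for the torsion subgroup of an abelian group $G$. A subgroup $H\subset G$ is \emph{pure} if $nH=H\cap nG$ for all $n$. The notation $F\subset_\varepsilon S$ means that each element of $F$ has distance less than $\varepsilon$ from $S$. A homomorphism and its matrix amplifications are denoted by the same letter.

By \cite[Proposition 2.3]{Bl}, every AH algebra is the limit of a sequence of finite direct sums of algebras $PM_k(C(X))P$ in which each $X$ is a connected finite complex. Such blocks are finitely generated $\Cs$-algebras, as is the section algebra of any bundle of matrix algebras over a finite complex.
\end{notion}

\begin{notion}{\bf (K-theory with coefficients)} (\cite{S})
Put
$$\K_j(B;\Q/\Z)=\varinjlim \K_j(B;\Z_n),\qquad \KQ(B)=\K_0(B;\Q/\Z).$$
These functors are homotopy invariant, stable and continuous, and they have six-term exact sequences. There is a natural Bockstein sequence
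\begin{equation}\label{bock}
0\to \K_0(B)\otimes\Q/\Z\to \KQ(B)\xrightarrow{\ \beta\ }\tor \K_1(B)\to 0 .
\end{equation}
We have $\KQ(M_r)=\Q/\Z$ and $\K_1(M_r;\Q/\Z)=0$.
\end{notion}

\begin{definition}
For a $\Cs$-algebra $B$, let $\N(B)$ be the group of all $x\in\KQ(B)$ such that $\pi_*(x)=0$ for every $r$ and every homomorphism $\pi:B\to M_r$.
\end{definition}

Every homomorphism $B\to B'$ maps $\N(B)$ into $\N(B')$. If $B$ is the section algebra of a bundle of matrix algebras over a path connected compact space, then all point evaluations are homotopic. In that case $\N(B)$ is the kernel of the map induced by any one of them.

\begin{theorem}[\cite{EGLN,GLN,TWW}]\label{class}
Unital simple separable infinite dimensional $\Cs$-algebras which have finite nuclear dimension and satisfy the UCT are classified by $\K_0$, the class of the unit, $\K_1$, the tracial simplex and its pairing with $\K_0$.
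\end{theorem}

We use this theorem only to recognize a UHF algebra.

\begin{lemma}[{\cite[Lemma III.3.2]{Dav}}]\label{perturb}
For $\varepsilon>0$ and $k\geq1$ there is $\delta>0$ with the following property. Let $G$ and $B$ be unital subalgebras of a unital $\Cs$-algebra, with $\dim G\leq k$. If a system of matrix units of $G$ lies within $\delta$ of $B$, then $uGu^*\subset B$ for some unitary $u\in\Cs(G,B)$ with $\|u-1\|<\varepsilon$.
\end{lemma}

\begin{notion}\label{euler}{\bf (Euler classes)}
For compact spaces we use \v{C}ech cohomology. Let $F$ be a complex vector bundle over a finite complex $M$, with Euler class $e(F)$, and let $Z$ be the zero set of a continuous section. If a class $\xi\in H^*(M)$, with coefficients in $\Z$ or $\Z_3$, restricts to zero on $Z$, then
$$\xi\cup e(F)=0.$$
Indeed, $\xi$ vanishes on an open neighbourhood of $Z$, the class $e(F)$ vanishes on $M\setminus Z$, and these two open sets cover $M$. In particular, $Z\neq\emptyset$ if $e(F)\ne0$.
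\end{notion}

\section{Counterexample}

In this section, we construct the algebra of Theorem \ref{thmA} and write it as a limit of simple AH algebras.

\begin{notion}\label{blocks}{\bf (Building blocks)}
For $m\geq2$, let $W_m$ be the closed unit disc with boundary points $z,z'$ identified when $z^m=(z')^m$. Then $\K^1(W_m)=0$, and the first Chern class identifies $\widetilde{\K}^0(W_m)$ with $H^2(W_m;\Z)=\Z_m$. Fix a line bundle $L$ whose Chern class is a generator.

Vector bundles over a connected 2-complex are determined by their rank and first Chern class, so $\CC^m\otimes L$ is trivial. The action of $M_m$ on $\CC^m\otimes L$ therefore gives a unital homomorphism
$$\alpha_m:M_m\to M_m(C(W_m)),\qquad [\alpha_m(e_{11})]=[L].$$
Set
\begin{align*}
C_m&=\{f\in C([0,1],C(W_m)) : f(0),f(1)\in\CC1\},\\
D_m&=\{f\in C([0,1],M_m(C(W_m))) : f(0)\in M_m(\CC1),\ f(1)\in\alpha_m(M_m)\}.
\end{align*}
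Both algebras have as spectrum the suspension of $W_m$, which is connected and three dimensional. The algebra $C_m$ is commutative. The algebra $D_m$ is the section algebra of a bundle with fibre $M_m$, so its nuclear dimension is at most three \cite{W1}. Fix a countable set $\Pi_m$ of point evaluations $D_m\to M_m$, taken at a dense subset of $[0,1]\times W_m$.

We need two unital homomorphisms. The first is the embedding
$$\iota_m:C_m\to D_m,\qquad \iota_m(f)=\diag(f,f(1),\dots,f(1)).$$
The second, $\gamma_m:C_m\to C_{2m}$, is induced by the map $W_{2m}\to W_m$, $z\mapsto z^2$.
\end{notion}

\begin{proposition}\label{Kblocks}
{\rm (i)} $\K_0(D_m)=\Z[1_{D_m}]\cong\Z$ and $\K_1(D_m)=0$.

{\rm (ii)} $\K_1(C_m)\cong\Z_m$, and $\gamma_m$ is injective on $\K_1$.

{\rm (iii)} $\iota_m$ induces an isomorphism $\N(C_m)\to\N(D_m)$, and both groups are cyclic of order $m$.
\end{proposition}

\begin{proof}
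(i) Evaluation at the endpoints gives an extension
$$0\to C_0((0,1)\times W_m,M_m)\to D_m\to M_m\oplus M_m\to0 .$$
The ideal has $\K_0=0$ and $\K_1=\K^0(W_m)$. Up to sign, the exponential map is $(a,b)\mapsto b[L]-a[1]$. It is surjective, and its kernel is generated by $(m,m)$, the image of the unit.

(ii) We have $\K_1(C_m)\cong H^2(W_m;\Z)$ naturally. The map $z\mapsto z^2$ has degree two on the 2-cell, so it induces multiplication by two from $\Z_m$ to $\Z_{2m}$.

(iii) Let $J=\{f\in C_m: f(1)=0\}$. Then $\K_0(J)=0$ and $\K_1(J)=\Z_m$, so $\KQ(J)\cong\Z_m$ by \eqref{bock}. Evaluation at $1$ gives extensions
$$0\to J\to C_m\to\CC\to0,\qquad 0\to M_m(J)\to D_m\to M_m\to0 .$$
Since $\K_1(\CC;\Q/\Z)=0$, their six-term sequences identify $\N(C_m)$ with $\KQ(J)$ and $\N(D_m)$ with $\KQ(M_m(J))$. On $J$, the map $\iota_m$ is the corner embedding into $M_m(J)$.
\end{proof}

\begin{remark}
By (i), the rank map $\K_0(D_m)\to\Z$ is injective with image $m\Z$, which is not pure. The group $\N(D_m)$ is exactly the kernel which appears on tensoring this map with $\Q/\Z$; compare \cite[Lemma 3.1]{AL}. Thus $D_m$ has the total K-theory of $\CC$, although $\N(D_m)\neq0=\N(\CC)$.
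\end{remark}

\begin{notion}\label{defR}
For $j\geq1$, put
$$R_j=D_2\oplus D_4\oplus\cdots\oplus D_{2^{j-1}}\oplus C_{2^j},$$
so that $R_1=C_2$. Embed $R_j$ unitally in $R_{j+1}$ by
$$(x_1,\dots,x_{j-1},f)\mapsto(x_1,\dots,x_{j-1},\iota_{2^j}(f),\gamma_{2^j}(f)),$$
and let $R=\overline{\bigcup_j R_j}$.

The coordinate projections define homomorphisms $p_i:R\to D_{2^i}$. The formula $(x_1,\dots,x_{j-1},f)\mapsto f(1)$ defines a character $\chi$ of $R$. Set
$$\Pi=\{\chi\}\cup\{\pi\circ p_i : i\geq1,\ \pi\in\Pi_{2^i}\},\qquad
\N_\Pi(R)=\bigcap_{\pi\in\Pi}\ker\pi_*\subset\KQ(R).$$
Since $p_1\oplus\cdots\oplus p_j$ is injective on $R_j$, the direct sum of the members of $\Pi$ is isometric on each $R_j$, and hence on $R$.
\end{notion}

\begin{proposition}\label{nosection}
The group $\K_1(R)$ is the Pr\"ufer group $\Z[\frac12]/\Z$, and every homomorphism $\K_1(R)\to\N_\Pi(R)$ is zero.
\end{proposition}

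\begin{proof}
The first assertion follows from Proposition \ref{Kblocks} (i) and (ii).

The maps $p_i$ induce a homomorphism
$$\N_\Pi(R)\to\prod_{i\geq1}\N(D_{2^i})\cong\prod_{i\geq1}\Z_{2^i}.$$
We claim that it is injective. Let $u$ be in its kernel, and represent $u$ by $(v_1,\dots,v_{j-1},w)\in\KQ(R_j)$. Applying $p_1,\dots,p_j$, we get $v_i=0$ for $i<j$ and $(\iota_{2^j})_*(w)=0$. Applying $\chi$, we get $w\in\N(C_{2^j})$. Hence $w=0$ by Proposition \ref{Kblocks} (iii), which proves the claim.

A product of finite groups has no nonzero divisible subgroup, whereas $\K_1(R)$ is divisible.
\end{proof}

\begin{notion}\label{constr}{\bf (Counterexample)}
Let $\pi_1,\pi_3,\pi_5,\dots$ be a list of $\Pi$ in which each member occurs infinitely often. Put $r_0=1$, and for $n\geq1$ define recursively
$$
d_n=r_0+\cdots+r_{n-1},\qquad
r_n=\begin{cases}d_n\dim\pi_n,& n\text{ odd},\\ d_n,& n\text{ even},\end{cases}
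\qquad k_n=n\,r_nd_n .
$$
Let
$$Y=\prod_{i\geq1}\CC P^{k_i},\qquad Y_n=\prod_{1\leq i<n}\CC P^{k_i}.$$
Let $L_0$ be the trivial line bundle, and for $i\geq1$ let $L_i$ be the tautological line bundle of the $i$th factor. We do not distinguish bundles or sections from their pullbacks along coordinate projections. Set
$$E_n=\bigoplus_{0\leq i<n}\CC^{r_i}\otimes L_i,\qquad B_n=\Gamma(Y_n,\End E_n).$$
The rank of $E_n$ is $d_n$. Since $Y_n$ has only even dimensional cells, $\K_1(B_n)=0$. Choose points $y_2,y_4,\dots$ in $Y$ such that every tail of this sequence is dense.

Put $A_n=M_{d_n}(R)\oplus B_n$, and define unital representations $\sigma_n:A_n\to M_{r_n}$ by
$$
\sigma_n(a,b)=\begin{cases}\pi_n(a),& n\text{ odd},\\ b(y_n),& n\text{ even}.\end{cases}
$$
Define unital embeddings $\varphi_n:A_n\to A_{n+1}$ by
$$
\varphi_n(a,b)=\Big(\diag\big(a,\ \sigma_n(a,b)\otimes1_R\big),\ \diag\big(b,\ \sigma_n(a,b)\otimes1_{L_n}\big)\Big).
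$$
We regard them as inclusions, and let
$$A=\overline{\textstyle\bigcup_n A_n}.$$
For $l>n$, the two components in $A_l$ of an element $x=(a,b)\in A_n$ are
\begin{equation}\label{composite}
\begin{gathered}
\diag\big(a,\ \sigma_n(x)\otimes1_R,\ \dots,\ \sigma_{l-1}(x)\otimes1_R\big),\\
\diag\big(b,\ \sigma_n(x)\otimes1_{L_n},\ \dots,\ \sigma_{l-1}(x)\otimes1_{L_{l-1}}\big).
\end{gathered}
\end{equation}

For $j\geq1$, put $A^j_n=M_{d_n}(R_j)\oplus B_n$. These subalgebras increase with both $n$ and $j$. Let $A^j=\overline{\bigcup_nA^j_n}$. Then
$$A^1\subset A^2\subset\cdots,\qquad A=\overline{\textstyle\bigcup_jA^j}=\overline{\textstyle\bigcup_nA^n_n}.$$
The last equality shows that $A$ is ASH. {\bf This notation remains in force until the end of Section 4.}
\end{notion}

\begin{lemma}\label{simple}
Each of $A,A^1,A^2,\dots$ is simple and has a unique tracial state.
\end{lemma}

\begin{proof}
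We treat $A$; the proof for $A^j$ is identical. Let $x=(a,b)\in A_n$ be nonzero. If $a\neq0$, then $\pi_l(a)\neq0$ for some odd $l\geq n$. If $b\neq0$, then $b(y_l)\neq0$ for some even $l\geq n$. In either case $\sigma_l(x)\neq0$ by \eqref{composite}. Thus both components of $x$ in $A_{l+1}$ have a nonzero constant matrix as a diagonal block, and $x$ is full in $A_{l+1}$. It follows that $A$ is simple.

Each $A_n$ has a tracial state, and hence so does $A$. By \eqref{composite}, the restriction to $A_n$ of a tracial state of $A_l$ has the form
$$\frac{d_n}{d_l}\,\tau'+\sum_{i=n}^{l-1}\frac{r_i}{d_l}\,\mathrm{tr}\circ\sigma_i ,$$
where $\tau'$ is a tracial state of $A_n$ and $\mathrm{tr}$ is the normalized matrix trace. Since $d_l\to\infty$, all tracial states of $A$ agree on $A_n$.
\end{proof}

The next lemma makes use of the fact that K-theory cannot tell $D_m$ from $\CC$.

\begin{lemma}\label{UHF}
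Let $G\subset M_d(D_m)$ be a finite dimensional unital subalgebra, let $F\subset M_d(D_m)$ be finite, and let $\varepsilon>0$. There is a finite direct sum $\rho$ of members of $\Pi_m$ with the following property. Put $d'=d(1+\dim\rho)$ and
$$\psi:M_d(D_m)\to M_{d'}(D_m),\qquad \psi(a)=\diag(a,\rho(a)\otimes1).$$
Then $\psi(G)\subset G'$ and $\psi(F)\subset_\varepsilon G'$ for some finite dimensional unital subalgebra $G'\subset M_{d'}(D_m)$.
\end{lemma}

\begin{proof}
Let $\rho_0,\rho_1,\dots$ list $\Pi_m$, each member occurring infinitely often. Let $U$ be the limit of the algebras $U_k=M_{d(m+1)^k}(D_m)$ under the embeddings $a\mapsto\diag(a,\rho_k(a)\otimes1)$.

The proof of Lemma \ref{simple}, with the second component omitted, shows that $U$ is simple with a unique tracial state. It satisfies the UCT and has nuclear dimension at most three. By Proposition \ref{Kblocks} (i), $\K_1(U)=0$, and each connecting map is multiplication by $m+1$ on $\K_0=\Z$. Hence
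$$(\K_0(U),[1])\cong\big(\Z[\tfrac1{m+1}],d\big),$$
and this determines the pairing with the trace. By Theorem \ref{class}, $U\cong M_d\otimes M_{(m+1)^\infty}$.

Therefore $F$ and the matrix units of $G$ can be approximated arbitrarily well from a finite dimensional unital subalgebra $G'$ of $U$. By Lemma \ref{perturb}, we may assume that $G'\subset U_k$ for some $k$. By the same lemma, applied inside $U_k$, we may conjugate $G'$ by a unitary close to $1$ so that it contains $G$. Finally, up to conjugation by a scalar unitary matrix, the embedding $U_0\to U_k$ is $a\mapsto\diag(a,\rho(a)\otimes1)$, where $\rho$ is a direct sum of copies of $\rho_0,\dots,\rho_{k-1}$.
\end{proof}

\begin{theorem}\label{AjAH}
Each $A^j$ is an AH algebra.
\end{theorem}

\begin{proof}
Write
$$A^j_n=\bigoplus_{1\leq i<j}M_{d_n}(D_{2^i})\oplus H_n,\qquad H_n=M_{d_n}(C_{2^j})\oplus B_n .$$
For $x\in A^j_n$ and $i<j$, let $x_i$ denote the component of $x$ in $M_{d_n}(D_{2^i})$. Call a subalgebra of $A^j_n$ \emph{standard} if it has the form $\bigoplus_{i<j}G_i\oplus H_n$, where each $G_i\subset M_{d_n}(D_{2^i})$ is finite dimensional and unital. A standard subalgebra is a homogeneous block.

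Let $S=\bigoplus G_i\oplus H_n$ be standard, let $F\subset A^j_n$ be finite, and let $\varepsilon>0$. We claim that there are $l>n$ and a standard $S'\subset A^j_l$ with $S\subset S'$ and $F\subset_\varepsilon S'$.

For each $i<j$, apply Lemma \ref{UHF} to $G_i$, $\{x_i:x\in F\}$ and $\varepsilon$. This gives $\rho_i$, $\psi_i$ and $G_i'$. Suppose $h\geq n$ is odd and $\pi_h=\pi\circ p_i$ with $\pi\in\Pi_{2^i}$. By \eqref{composite}, the restriction of $\sigma_h$ to $A^j_n$ contains $x\mapsto\pi(x_i)$ as a direct summand. Each $\pi\in\Pi_{2^i}$ arises in this way for infinitely many $h$. So we can choose $l$ such that, for every $i<j$, the representation $\sigma_n\oplus\cdots\oplus\sigma_{l-1}$ of $A^j_n$ contains $x\mapsto\rho_i(x_i)$. Let $\rho_i':A^j_n\to M_{t_i}$ be the complementary summand.

By \eqref{composite}, there are scalar unitary matrices $w_i\in M_{d_l}$ such that the component in $M_{d_l}(D_{2^i})$ of any $x\in A^j_n$ is
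$$w_i\diag\big(\psi_i(x_i),\ \rho_i'(x)\otimes1\big)w_i^* .$$
Hence the claim holds with
$$S'=\bigoplus_{i<j}w_i\big(G_i'\oplus M_{t_i}(\CC1)\big)w_i^*\ \oplus H_l .$$

Choose a dense sequence in each $A^j_n$, and start with any standard $S_1\subset A^j_{n_1}$. Given a standard $S_k\subset A^j_{n_k}$, apply the claim with $\varepsilon=1/k$ and with $F$ consisting of the first $k$ terms of the sequences in $A^j_{n_1},\dots,A^j_{n_k}$. We obtain homogeneous blocks $S_1\subset S_2\subset\cdots$ whose union is dense in $A^j$.
\end{proof}

\section{Euler classes and finite dimensional representations}

In this section, we show that the representations $\sigma_n$ extend over arbitrary finite subsets of $A$, provided that $n$ is large.

\begin{notion}\label{theta}
For $y\in Y$, consider the Hilbert space
$$\mathcal H_y=\bigoplus_{i\geq0}\CC^{r_i}\otimes(L_i)_y .$$
Its first $l$ summands form the fibre $(E_l)_y$. For $x=(a,b)\in A_l$, put
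$$\Theta_y(x)=b(y)\oplus\bigoplus_{i\geq l}\sigma_i(x)\otimes1 .$$
This formula is compatible with the connecting maps, so it defines a unital representation $\Theta_y$ of $A$ on $\mathcal H_y$.
\end{notion}

\begin{theorem}\label{extend}
Let $n\geq1$, and let $s_1,\dots,s_n\in A$ be self-adjoint. Then $\sigma_n$ extends to a homomorphism
$$\Cs(A_n,s_1,\dots,s_n)\to M_{r_n}.$$
\end{theorem}

\begin{proof}
Let $Q_y$ be the projection of $\mathcal H_y$ onto $\CC^{r_n}\otimes(L_n)_y$, and put
$$h(y)=\max_{1\leq\nu\leq n}\|Q_y\Theta_y(s_\nu)(1-Q_y)\| .$$
We show that $h$ has a zero.

Case 1: All the $s_\nu$ belong to some $A_l$ with $l>n$. Then $y\mapsto Q_y\Theta_y(s_\nu)(1-Q_y)$ is a continuous section, over $Y_l$, of the vector bundle
$$F=\bigoplus_{0\leq i<l,\ i\neq n}\Hom\big(\CC^{r_i}\otimes L_i,\ \CC^{r_n}\otimes L_n\big).$$
So $h$ is continuous, and its zeros are those of a section of $F^{\oplus n}$. Write $t_i=c_1(L_i)$, so that $t_0=0$ and
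$$H^*(Y_l;\Z)=\Z[t_1,\dots,t_{l-1}]/(t_1^{k_1+1},\dots,t_{l-1}^{k_{l-1}+1}).$$
We have
$$e(F^{\oplus n})=\prod_{0\leq i<l,\ i\neq n}(t_n-t_i)^{n r_ir_n}.$$
In this product, the monomial
$$t_n^{\,n r_nd_n}\prod_{n<i<l}t_i^{\,n r_ir_n}$$
has coefficient $\pm1$. It is nonzero in $H^*(Y_l;\Z)$, since $nr_nd_n=k_n$ and $nr_ir_n\leq ir_id_i=k_i$ for $i>n$. Hence $e(F^{\oplus n})\neq0$, and $h$ has a zero by \ref{euler}.

Case 2: The $s_\nu$ are arbitrary. Approximate them by self-adjoint elements of $\bigcup_lA_l$. By Case 1, $h$ is a uniform limit of continuous functions on the compact space $Y$, each of which has a zero. So $h$ has a zero.

Let $h(y)=0$. As the $s_\nu$ are self-adjoint, $Q_y$ commutes with each $\Theta_y(s_\nu)$. It also commutes with $\Theta_y(x)$ for $x\in A_n$, and $\Theta_y(x)$ acts on its range as $\sigma_n(x)$. Thus $x\mapsto Q_y\Theta_y(x)Q_y$ is the required homomorphism.
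\end{proof}

\section{Obstruction: approximate homogeneity}

In this section, we introduce the invariant which separates $A$ from the AH algebras, and we prove Theorem \ref{thmA}.

\begin{definition}
For a $\Cs$-algebra $B$, let $\Nfg(B)\subset\KQ(B)$ be the union of the images of the groups $\N(S)$, where $S$ runs over the finitely generated $\Cs$-subalgebras of $B$.
\end{definition}

This is a directed union, so $\Nfg(B)$ is a subgroup. Every homomorphism $B\to B'$ maps $\Nfg(B)$ into $\Nfg(B')$.

\begin{proposition}\label{AHsplit}
If $B$ is an AH algebra, there is a homomorphism $\lambda:\tor\K_1(B)\to\Nfg(B)$ with $\beta\circ\lambda=\mathrm{id}$.
\end{proposition}

\begin{proof}
First let $S=PM_k(C(X))P\neq0$, with $X$ a connected finite complex. Then $\K_0(S)=\Z\oplus\widetilde{\K}^0(X)$, and a point evaluation induces the projection onto $\Z$. Together with \eqref{bock}, this gives an exact sequence
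$$0\to\widetilde{\K}^0(X)\otimes\Q/\Z\to\N(S)\xrightarrow{\ \beta\ }\tor\K_1(S)\to0 .$$
Thus $\beta:\N(S)\to\tor\K_1(S)$ is surjective with divisible kernel. The same holds for finite direct sums of such algebras.

By \ref{conv}, $B$ is the limit of a sequence of such sums $S_k$. Passing to the limit, we see that the subgroup $\varinjlim\N(S_k)$ of $\KQ(B)$ maps onto $\tor\K_1(B)$ with divisible kernel. Divisible groups are injective, so this surjection splits. Since each $S_k$ is finitely generated, $\varinjlim\N(S_k)\subset\Nfg(B)$.
\end{proof}

We now turn to $A$. Identify the K-groups of $M_{d_n}(R)$ with those of $R$. The map $\varphi_n$ is the orthogonal sum of the corner embedding
$$(a,b)\mapsto(\diag(a,0),\diag(b,0))$$
and a homomorphism which factors through $\sigma_n$. Since $\K_1(B_n)=0$ and $\K_1(M_{r_n})=0$, we may identify $\K_1(A)$ with $\K_1(R)$.

\begin{proposition}\label{retract}
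There is a homomorphism $\mu:\Nfg(A)\to\N_\Pi(R)$ with $\beta\circ\mu=\beta$.
\end{proposition}

\begin{proof}
We have $\KQ(A_n)=\KQ(R)\oplus\KQ(B_n)$. Let $c_n:B_n\to B_{n+1}$ be the corner embedding. The decomposition of $\varphi_n$ just described shows that
\begin{equation}\label{stable}
(\varphi_n)_*(u,v)=(u,(c_n)_*v)\qquad\text{whenever }(\sigma_n)_*(u,v)=0 .
\end{equation}
The subgroup $T_n=\N_\Pi(R)\oplus\N(B_n)$ is killed by $(\sigma_n)_*$. By \eqref{stable}, it is mapped into $T_{n+1}$, and
$$T:=\varinjlim T_n=\N_\Pi(R)\oplus\varinjlim\N(B_n)$$
is a subgroup of $\KQ(A)$. The map $\beta$ vanishes on the second summand, because $\K_1(B_n)=0$. So it suffices to prove that $\Nfg(A)\subset T$, and to let $\mu$ be the projection onto the first summand.

Let $x\in\Nfg(A)$ be the image of $z\in\N(S)$, where $S\subset A$ is finitely generated. By continuity of $\KQ$, the class $x$ is also the image of some $x_m\in\KQ(A_m)$. For $n\geq m$, let $x_n=(u_n,v_n)$ be the image of $x_m$ in $\KQ(A_n)$.

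The algebra $A$ is the directed union of the subalgebras $\Cs(A_m,F)$, where $F$ runs over the finite sets of self-adjoint elements which contain a generating set of $S$. By continuity again, $z$ and $x_m$ have the same image in $\KQ(\Cs(A_m,F))$ for one such $F$. Put $n_0=\max(m,|F|)$. For $n\geq n_0$, Theorem \ref{extend} extends $\sigma_n$ to a finite dimensional representation $\widetilde\sigma_n$ of $\Cs(A_n,F)$. Therefore
$$(\sigma_n)_*(x_n)=(\widetilde\sigma_n|_S)_*(z)=0,\qquad n\geq n_0 .$$

By \eqref{stable}, $u_n=u$ is independent of $n\geq n_0$. For odd $n\geq n_0$, we have $(\pi_n)_*(u)=0$. Every member of $\Pi$ occurs among these $\pi_n$, so $u\in\N_\Pi(R)$. For even $n\geq n_0$, the class $v_n$ is killed by a point evaluation of $B_n$. Since $Y_n$ is connected, $v_n\in\N(B_n)$. Hence $x_n\in T_n$ for such $n$, and $x\in T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
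By \ref{constr} and Lemma \ref{simple}, $A$ is a unital simple separable ASH algebra with a unique tracial state. Part (i) follows from Lemma \ref{simple} and Theorem \ref{AjAH}.

For (ii), suppose that $B$ is AH and that $f:B\to A$ induces an isomorphism on $\K_1$. Then $\K_1(B)\cong\K_1(R)$ is a torsion group. With $\lambda$ and $\mu$ as in Propositions \ref{AHsplit} and \ref{retract}, consider the composition
$$\K_1(R)=\K_1(A)\xrightarrow{f_*^{-1}}\K_1(B)\xrightarrow{\ \lambda\ }\Nfg(B)\xrightarrow{\ f_*\ }\Nfg(A)\xrightarrow{\ \mu\ }\N_\Pi(R).$$
By naturality of $\beta$, it is a right inverse of $\beta:\N_\Pi(R)\to\K_1(R)$. By Proposition \ref{nosection}, it is zero, while $\K_1(R)\neq0$. This is a contradiction.

It follows that $A$ is not isomorphic or homotopy equivalent to an AH algebra. Stabilizations of AH algebras are AH, and so are their corners by projections. Hence $A$ is not stably isomorphic to an AH algebra either.
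\end{proof}

\begin{remark}
The Bockstein map $\N(R_j)\to\K_1(R_j)$ is split by the summand $\N(C_{2^j})$, in agreement with Theorem \ref{AjAH}. In $R_{j+1}$, this splitting acquires a nonzero component in $\N(D_{2^j})$. If the rank maps of the blocks had pure image, such a discrepancy would lie in a divisible group and could be corrected, as in Proposition \ref{AHsplit}. Here it lies in a finite group, and the discrepancies accumulate.

The algebras $A^n_n$ are finite direct sums of section algebras of matrix bundles. Some authors allow all such algebras in the definition of approximate homogeneity (see the discussion in \cite{W2}). Theorem \ref{thmA} concerns the usual definition, and it shows that the two definitions differ even for simple locally AH algebras.
\end{remark}

\section{Obstruction: the opposite algebra}

In this section, we run the argument of Section 3 over a parameter space and prove Theorem \ref{thmB}.

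Let $\beta_3$ be the mod 3 Bockstein operation in cohomology, and let $P^i$ be the mod 3 Steenrod powers. For $\delta\in H^3(X;\Z)$ with reduction $\bar\delta\in H^3(X;\Z_3)$, put
$$u(\delta)=\beta_3P^1\bar\delta\in H^8(X;\Z_3),\qquad v(\delta)=\beta_3P^3P^1\bar\delta\in H^{20}(X;\Z_3).$$
Both operations are natural and additive.

\begin{lemma}\label{space}
There are a connected finite CW complex $X$ and a class $\delta\in H^3(X;\Z)$ such that $3\delta=0$ and $u(\delta)^5=v(\delta)^2\neq0$.
\end{lemma}

\begin{proof}
Let $M$ be a classifying space for $\Z_3\times\Z_3$ with finite skeleta $M^{(k)}$. Then
$$H^*(M;\Z_3)=\Lambda(a,b)\otimes\Z_3[s,t],$$
where $a,b$ have degree one, $s=\beta_3a$ and $t=\beta_3b$. Let $\delta_0$ be the integral Bockstein of $ab$. Then $3\delta_0=0$ and $\bar\delta_0=sb-at$, so that
$$u(\delta_0)=s^3t-st^3,\qquad v(\delta_0)=s^9t-st^9 .$$
The classes $u(\delta_0)^5$ and $v(\delta_0)^2$ have degree $40$. They are linearly independent, since they are nonzero, the first is odd in $s$, and the second is even in $s$. So there is an integral cellular 40-chain $c$ whose reduction mod 3 is a cycle on which both take the value $1$.

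The Hurewicz map from $\pi_{40}(M^{(40)},M^{(39)})$ to the group of cellular 40-chains is surjective. Choose a representative of $c$, and form $X$ by attaching one 40-cell to $M^{(39)}$ along its boundary. We get a cellular map $X\to M$ which is the identity on $M^{(39)}$ and takes the new cell to $c$. This cell is a cycle mod 3, so $H^{40}(X;\Z_3)=\Z_3$. The pullback $\delta$ of $\delta_0$ is as required.
\end{proof}

\begin{notion}\label{constr2}
By Serre's theorem \cite{Gr}, every torsion class in the third integral cohomology of a finite CW complex is the Dixmier--Douady class of a bundle of matrix algebras. Let $\mathcal D$ be a bundle over $X$ with fibre $M_m$ and class $\delta$, and let $D$ be its section algebra. Recall that the Dixmier--Douady class is natural and Morita invariant, and that it changes sign on passing to the opposite bundle \cite{RW}.

We now define $d_n,Y,Y_n,L_n,E_n,B_n,\mathcal H_y$ as in \ref{constr} and \ref{theta}, but with the following new values of $r_n$ and $k_n$. Put $r_0=1$. Once $r_i$ and $k_i$ are known for $i<n$, so is the algebra $G_n=D\otimes B_n$. Choose $g_n\geq g_{n-1}$, where $g_0=1$, such that $G_n$ is generated by $g_n$ self-adjoint elements. Set
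$$r_n=md_n,\qquad k_n=n\,g_nm^2r_nd_n .$$

The algebra $G_n$ consists of the sections of $\mathcal G_n=\mathcal D\otimes\End E_n$ over $X\times Y_n$. This bundle has fibre $M_{r_n}$, and its class is the pullback of $\delta$. Choose a sequence $(z_n)$ in $X\times Y$ with dense tails, and let $\sigma_n:G_n\to M_{r_n}$ be evaluation at $z_n$. Let $G$ be the limit of the $G_n$ under the unital embeddings
$$a\mapsto\diag\big(a,\ 1_D\otimes\sigma_n(a)\otimes1_{L_n}\big).$$
Then $G$ is unital, separable and ASH. By the proof of Lemma \ref{simple}, it is simple and has a unique tracial state $\tau$.
\end{notion}

\begin{lemma}\label{extend2}
Let $F\subset G$ be a nonempty set of at most $ng_n$ self-adjoint elements. There is a compact set $Z\subset X\times Y$ such that

{\rm (i)} the projection $q:Z\to X$ is injective on $H^*(X;\Z_3)$;

{\rm (ii)} the pullback map $G_n\to\Gamma(Z,\mathcal G_n)$ extends to a homomorphism $\Psi:\Cs(G_n,F)\to\Gamma(Z,\mathcal G_n)$.
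\end{lemma}

\begin{proof}
For $z=(x,y)\in X\times Y$, define a homomorphism $\Theta_z:G\to\mathcal D_x\otimes B(\mathcal H_y)$ by
$$\Theta_z(a)=a(z)\oplus\bigoplus_{i\geq l}1\otimes\sigma_i(a)\otimes1,\qquad a\in G_l .$$
Let $Q_z$ be the tensor product of $1\in\mathcal D_x$ with the projection onto $(E_n)_y$. Put
$$h(z)=\max_{s\in F}\|Q_z\Theta_z(s)(1-Q_z)\|,\qquad Z=h^{-1}(0).$$
Approximation from the finite stages shows that $h$ is continuous, and that $z\mapsto Q_z\Theta_z(a)Q_z$ is a continuous section of $\mathcal G_n$ for every $a\in G$. For $z\in Z$, the projection $Q_z$ commutes with $\Theta_z(\Cs(G_n,F))$. This gives (ii).

For (i), suppose that $\xi\in H^*(X;\Z_3)$ pulls back to zero on $Z$. By continuity of \v{C}ech cohomology, it pulls back to zero on $\{h\leq\varepsilon\}$ for some $\varepsilon>0$. Approximate each $s\in F$ within $\varepsilon$ by a self-adjoint $s'\in G_l$, where $l>n$. The functions $Q_z\Theta_z(s')(1-Q_z)$ together form a section, over $X\times Y_l$, of a bundle
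$$V=\bigoplus_{n\leq i<l}V_i\otimes L_i^* .$$
Here $V_i$ is pulled back from $X\times Y_n$ and has rank $\nu_i=|F|\,m^2r_id_n\leq k_i$.

Let $Z'$ be the zero set of this section. Its preimage $Z'\times\prod_{i\geq l}\CC P^{k_i}$ lies in $\{h\leq\varepsilon\}$, so $\xi$ pulls back to zero on $Z'$. By \ref{euler}, $\xi\cup e(V)=0$.

Now $H^*(X\times Y_l;\Z_3)$ is free over $H^*(X\times Y_n;\Z_3)$ on the monomials $\prod_{n\leq i<l}t_i^{e_i}$ with $0\leq e_i\leq k_i$, where $t_i=c_1(L_i)$. The class $e(V_i\otimes L_i^*)$ is a polynomial in $t_i$ of degree $\nu_i$ with leading coefficient $\pm1$. So the coefficient of $\prod t_i^{\nu_i}$ in $\xi\cup e(V)$ is $\pm\xi$. Hence $\xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Suppose that there is an isomorphism $G^{\op}\otimes\mathcal K\to G\otimes\mathcal K$, where $\mathcal K$ denotes the compact operators. It scales $\tau\otimes\mathrm{Tr}$ by a constant $c>0$. Its inverse, viewed as a map between the opposite algebras, is an isomorphism of the same kind with constant $1/c$. So we may assume that $c\leq1$. We then obtain an isomorphism
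$$\theta:G^{\op}\to pM_k(G)p,$$
where $p\in M_k(G_n)$ is a projection with $(\tau\otimes\mathrm{Tr})(p)=c$. Increasing $n$, we may assume that $n\geq k^2$.

Apply $\theta$ to $g_n$ self-adjoint generators of $G_n^{\op}$. The entries of the resulting self-adjoint matrices lie in the linear span of a set $F$ of at most $k^2g_n\leq ng_n$ self-adjoint elements. Let $Z$, $q$ and $\Psi$ be given by Lemma \ref{extend2}. By (i), $Z$ is nonempty, and by (ii) we have a unital homomorphism
$$\Psi\circ\theta:G_n^{\op}\to\Gamma\big(Z,\,pM_k(\mathcal G_n)p\big).$$

Since $X\times Y_n$ is connected, $p$ has constant rank, equal to $cr_n\leq r_n$. All irreducible representations of $G_n^{\op}$ have dimension $r_n$. Hence $c=1$, and $\Psi\circ\theta$ is irreducible at each point of $Z$. So it maps the centre into the centre, and thereby defines a continuous map $Z\to X\times Y_n$. Moreover, it identifies the pullback of $\mathcal G_n^{\op}$ along this map with $pM_k(\mathcal G_n)p$. Let $f:Z\to X$ be the first coordinate of this map. Comparing Dixmier--Douady classes, we get
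$$f^*\delta=-q^*\delta .$$

Pull back the relation $u(\delta)^5=v(\delta)^2$ along $f$ and along $q$. This gives
$$-q^*\big(u(\delta)^5\big)=q^*\big(v(\delta)^2\big)=q^*\big(u(\delta)^5\big).$$
As the coefficients are in $\Z_3$, it follows that $q^*(v(\delta)^2)=0$. This contradicts Lemma \ref{space} and Lemma \ref{extend2} (i).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AEGL} Q. An, S. Eilers, G. Gong and Z. Liu, \emph{Subhomogeneity in the classification of real rank zero $\Cs$-algebras}, arXiv:2411.02173.

\bibitem{AL} Q. An and Z. Liu, \emph{Total Cuntz semigroup, extension and Elliott conjecture with real rank zero}, arXiv:2303.06835.

\bibitem{Bl} B. Blackadar, \emph{Matricial and ultramatricial topology}, in: Operator algebras, mathematical physics, and low-dimensional topology (Istanbul, 1991), A K Peters, 1993, 11--38.

\bibitem{Br} O. Bratteli, \emph{Inductive limits of finite dimensional $\Cs$-algebras}, Trans. Amer. Math. Soc. 171 (1972), 195--234.

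\bibitem{Da} M. Dadarlat, \emph{Nonnuclear subalgebras of AF algebras}, Amer. J. Math. 122 (2000), 581--597.

\bibitem{DE} M. Dadarlat and S. Eilers, \emph{Approximate homogeneity is not a local property}, J. Reine Angew. Math. 507 (1999), 1--13.

\bibitem{Dav} K. R. Davidson, \emph{$\Cs$-algebras by example}, Fields Institute Monographs 6, Amer. Math. Soc., 1996.

\bibitem{Ell} G. A. Elliott, \emph{On the classification of $\Cs$-algebras of real rank zero}, J. Reine Angew. Math. 443 (1993), 179--219.

\bibitem{EGLN} G. A. Elliott, G. Gong, H. Lin and Z. Niu, \emph{On the classification of simple amenable $\Cs$-algebras with finite decomposition rank, II}, arXiv:1507.03437.

\bibitem{ENST} G. A. Elliott, Z. Niu, L. Santiago and A. Tikuisis, \emph{Decomposition rank of approximately subhomogeneous $\Cs$-algebras}, arXiv:1505.06100.

\bibitem{FH} I. Farah and I. Hirshberg, \emph{Simple nuclear $\Cs$-algebras not isomorphic to their opposites}, Proc. Natl. Acad. Sci. USA 114 (2017), 6244--6249.

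\bibitem{GLN} G. Gong, H. Lin and Z. Niu, \emph{A classification of finite simple amenable $\mathcal Z$-stable $\Cs$-algebras, I and II}, C. R. Math. Acad. Sci. Soc. R. Can. 42 (2020), 63--450 and 451--539.

\bibitem{Go} K. R. Goodearl, \emph{Notes on a class of simple $\Cs$-algebras with real rank zero}, Publ. Mat. 36 (1992), 637--654.

\bibitem{Gr} A. Grothendieck, \emph{Le groupe de Brauer I}, in: Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968, 46--66.

\bibitem{HP} I. Hirshberg and N. C. Phillips, \emph{Simple nuclear $\Cs$-algebras with an internal asymmetry}, Anal. PDE 16 (2023), 711--745.

\bibitem{KT} E. Kessinger and A. S. Toms, \emph{Subquadratic growth and uniform property $\Gamma$}, arXiv:2607.23817.

\bibitem{Lin} H. Lin, \emph{Locally AH-algebras}, Mem. Amer. Math. Soc. 235 (2015), no. 1107; arXiv:1104.0445.

\bibitem{LZ} Z. Liu and T. Zhang, \emph{Approximate subhomogeneity in extensions of $\Cs$-algebras of real rank zero}, arXiv:2611.41783.

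\bibitem{Ph} N. C. Phillips, \emph{Continuous-trace $\Cs$-algebras not isomorphic to their opposite algebras}, Internat. J. Math. 12 (2001), 263--275.

\bibitem{PV} N. C. Phillips and M. G. Viola, \emph{A simple separable exact $\Cs$-algebra not anti-isomorphic to itself}, Math. Ann. 355 (2013), 783--799.

\bibitem{RW} I. Raeburn and D. P. Williams, \emph{Morita equivalence and continuous-trace $\Cs$-algebras}, Math. Surveys Monogr. 60, Amer. Math. Soc., 1998.

\bibitem{S} C. Schochet, \emph{Topological methods for $\Cs$-algebras IV: mod $p$ homology}, Pacific J. Math. 114 (1984), 447--468.

\bibitem{TWW} A. Tikuisis, S. White and W. Winter, \emph{Quasidiagonality of nuclear $\Cs$-algebras}, Ann. of Math. 185 (2017), 229--284.

\bibitem{V} J. Villadsen, \emph{On the stable rank of simple $\Cs$-algebras}, J. Amer. Math. Soc. 12 (1999), 1091--1102.

\bibitem{W1} W. Winter, \emph{Decomposition rank of subhomogeneous $\Cs$-algebras}, Proc. London Math. Soc. 89 (2004), 427--456.

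\bibitem{W2} W. Winter, \emph{Simple $\Cs$-algebras with locally finite decomposition rank}, J. Funct. Anal. 243 (2007), 394--425.

\end{thebibliography}

\end{document}
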